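\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ci}{\mathcal C}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Err}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Finding the Brownian Coalescent Point Process\\ in Structured Populations of Constant Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a neutral population with one individual at each site of a network (the voter model), whose ancestral lineages are coalescing random walks. We ask when a family of age $t$ has the genealogy of a critical branching process. First, for any sequence of transitive networks, finite or infinite, and any sequence of times $t$, we prove that three properties are equivalent: the genealogy of a surviving family converges to the killed Brownian coalescent point process (CPP); the density of coalescing walks decays like the inverse of time on the scale $t$; the return probability $p$ of one walk satisfies $tp(t)=o(\int_0^tp)$. The density is then asymptotic to $t^{-1}\int_0^tp$. In particular, the Bramson--Griffeath asymptotics hold on every infinite transitive graph whose growth is not linear. Second, we obtain the density and the genealogy on transient unimodular random graphs with an integrable heat kernel, which include supercritical percolation clusters in dimension $d\ge3$. The local branching structure that Lambert and Schertzer found in the Kingman coalescent thus persists far beyond exchangeable populations.
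\end{abstract}

\section{Introduction}

The purpose of this paper is to decide which populations of constant size look locally like branching processes. Two objects are involved. One is the \emph{killed Brownian coalescent point process} (CPP) of Popovic \cite{P04}, the limiting genealogy of a critical branching process conditioned to survive for a long time (see \cite{HJR20,FS23,BH26} for later developments). The other is the \emph{voter model}, or Moran model on a network, in which each site carries one individual and each birth displaces somebody else.

Lambert and Schertzer \cite{LS16} put forward the principle that in a large population of constant size, a family with a recent common ancestor has a CPP as its genealogy. They proved it for the Kingman coalescent, using exchangeability and exact formulae. In a structured population the principle can fail. Relatives live close together, so a family competes with itself even when it is a negligible part of the population. On $\Z$, for instance, a family is an interval and only its endpoints move.\\

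The question is closely tied to a classical problem on particle systems. By duality, the probability $\rho(t)$ that a family survives until time $t$ is the density at time $t$ of coalescing random walks started from every site. On $\Z^d$, $d\ge2$, Sawyer \cite{S79} found the limiting family size and Bramson and Griffeath \cite{BG80} found the asymptotics of $\rho(t)$. See \cite{BK00,CP04} for other approaches and \cite{BCL01} for the super-Brownian limit of a family. On finite graphs, the Kingman and Wright--Fisher limits of \cite{C89,O13,CCC16} describe the times at which boundedly many lineages remain. The earlier times form the `Big Bang' regime studied by Hermon, Li, Yao and Zhang \cite{HLYZ22}, which is the closest work to ours. They obtained the density on infinite transitive graphs that are both transient and unimodular, on finite transitive graphs under conditions of transience or mixing type, and on the configuration model with bounded degrees at least $3$ and its local limit.

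We treat two kinds of population.
\begin{enumerate}
\item[(i)] (\emph{Homogeneous populations}) All sites are alike. Let $p(s)$ be the return probability of one lineage. We show that the condition
\begin{equation}\label{eq:intro}
t\,p(t)=o\Big(\int_0^tp(s)\,ds\Big)
\end{equation}
is \emph{necessary and sufficient} for convergence to the CPP, and also for the density to decay like the inverse of time. It implies $\rho(t)\sim t^{-1}\int_0^tp(s)\,ds$. The network may vary with $t$, and no assumption is made on transience, unimodularity, mixing or the range of migration. On an infinite transitive graph, \eqref{eq:intro} fails only when the growth is linear.
\item[(ii)] (\emph{Random habitats}) The sites are alike only in law. We obtain the CPP and the sharp density on ergodic unimodular random graphs of bounded degree whose heat kernel is integrable, and on finite graphs approximating them. This covers supercritical percolation on $\Z^d$, $d\ge3$, where to our knowledge the asymptotic density was not known.
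\end{enumerate}

The proof requires no estimate on the joint behaviour of many lineages beyond a simple moment bound. The sizes of distinct families are negatively correlated, so the variance of the size of a family is subadditive in time. If this variance is nearly \emph{additive}, then the covariances between subfamilies, which all have the same sign, must be negligible. The branching property follows.

Section~\ref{sec:prelim} contains the definitions and the variance identity behind this observation. In Section~\ref{sec:upper}, we bound the density on an arbitrary network (Proposition~\ref{prop:upper}). In Section~\ref{sec:core}, we prove that linear growth of the variance leads to the CPP (Theorem~\ref{thm:core}), and we describe the family of a sample conditioned to have a recent common ancestor (Corollary~\ref{cor:sample}). Case (i) is settled in Section~\ref{sec:hom} (Theorem~\ref{thm:hom}) and case (ii) in Section~\ref{sec:rand} (Theorem~\ref{thm:rand}).

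We end with a conjecture. Case (i) allows recurrence and case (ii) allows disorder, but neither allows both. We expect that the planar supercritical percolation cluster also has the CPP as its limiting genealogy, with a mean density asymptotic to a constant multiple of $(\log t)/t$.

\section{Preliminaries: Voter Models and Coalescent Point Processes}\label{sec:prelim}

\subsection{The Voter Model on a Network}

Fix $\Delta\ge1$ once and for all. A \emph{network} is a finite or countable set $V$ with weights $\pi(x)\in[1,\Delta]$ and symmetric conductances $c(x,y)\ge0$, $x\ne y$, such that $\sup_x\sum_yc(x,y)<\infty$. Along a sequence of networks, the last bound need not be uniform.

At the times of independent Poisson processes of rates $q(x,y):=c(x,y)/\pi(x)$, the individual at $x$ is replaced by an offspring of the individual at $y$. Backward in time, the ancestral lineages are Markov chains with jump rates $q$ which move independently until they meet and then merge. We write $p_s(x,y)$ for the transition probabilities and $P_sf(x):=\sum_yp_s(x,y)f(y)$. Note that $\pi(x)p_s(x,y)=\pi(y)p_s(y,x)$.

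For a finite set $A\subseteq V$, let $\xi^A_s$ be the set of descendants at time $s$ of the individuals in $A$ at time $0$, and let $W^A_s:=\pi(\xi^A_s)$ be its mass. We write $\xi^x_s$ and $W^x_s$ when $A=\{x\}$. The cardinality of $\xi^A$ is dominated by a Yule process, so all the moments used below are finite. Since $\P(z\in\xi^o_s)=p_s(z,o)$, for $f\ge0$ we have
\begin{equation}\label{eq:first}
\E\sum_{z\in\xi^o_s}\pi(z)f(z)=\pi(o)P_sf(o).
\end{equation}
Three functions will be used throughout:
\[
\gamma_s(x):=\frac{\Var W^x_s}{\pi(x)},\qquad
\rho_s(x):=\frac{\P(\xi^x_s\ne\emptyset)}{\pi(x)},\qquad
g_s(x):=\int_0^s\sup_y\frac{p_r(x,y)}{\pi(y)}\,dr .
\]
By duality, $\pi(x)\rho_s(x)$ is the probability that $x$ is occupied at time $s$ by coalescing walks started from every site.

\subsection{Family Sizes}

The competition within a finite set $A$ is measured by
\[
D_s(A):=\sum_{x\in A}\pi(x)\gamma_s(x)-\Var W^A_s=-\sum_{x,y\in A,\ x\ne y}\Cov(W^x_s,W^y_s).
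\]

\begin{lemma}\label{lem:var}
The process $W^A$ is a martingale, and $\Cov(W^x_s,W^y_s)\le0$ for $x\neq y$. Hence $D_s(A)\ge0$. For $\delta>0$ and every integer $K\ge1$,
\begin{equation}\label{eq:key}
\sum_{k=0}^{K-1}P_{k\delta}\gamma_\delta(o)-\gamma_{K\delta}(o)=\frac1{\pi(o)}\sum_{k=0}^{K-1}\E D_\delta(\xi^o_{k\delta})\ \ge\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
A pair $x\notin\xi^A_s$, $y\in\xi^A_s$ contributes $\pi(x)q(x,y)-\pi(y)q(y,x)=0$ to the drift of $W^A$. Two distinct families change at the same time only when one takes a site from the other. The quadratic covariation of their masses is therefore nonpositive. Finally, by orthogonality of martingale increments and the Markov property,
\[
\Var W^o_{K\delta}=\sum_{k<K}\E\Big[\sum_{z\in\xi^o_{k\delta}}\pi(z)\gamma_\delta(z)-D_\delta(\xi^o_{k\delta})\Big],
\]
and \eqref{eq:key} follows from \eqref{eq:first}.
\end{proof}

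\begin{lemma}\label{lem:mom}
Let $w=\pi(A)$ and $m=\Delta+\sup_x\gamma_s(x)$. For $k\in\{1,2,4,8,\dots\}$ there is a constant $C_k$, depending only on $k$, such that
\[
\E(W^A_s-w)^{2k}\le C_k\,m^kw(w+m)^{k-1},\qquad \E(W^A_s)^{2k}\le C_k\,w(w+m)^{2k-1}.
\]
\end{lemma}

\begin{proof}
The first bound implies the second, and for $k=1$ it follows from $D_s(A)\ge0$. Let $k\ge2$ and assume that $\E W_s^k\le Cw(w+m)^{k-1}$, where $W=W^A$. The predictable quadratic variation $Q$ of $W$ is continuous. By the case $k=1$, the conditional expectation of $Q_s-Q_r$ given the past at time $r\le s$ is at most $mW_r$. Arguing as in Garsia's lemma,
\begin{align*}
\E Q_s^k&=k(k-1)\,\E\int_0^sQ_r^{k-2}(Q_s-Q_r)\,dQ_r\\
&\le k(k-1)m\,\E\int_0^sQ_r^{k-2}W_r\,dQ_r=km\,\E[W_sQ_s^{k-1}],
\end{align*}
where the last step uses that $W$ is a martingale. H\"older's inequality gives $\E Q^k_s\le(km)^k\E W_s^k$. The jumps of $W$ are at most $\Delta\le m$, so the Burkholder--Rosenthal inequality \cite{B73} gives
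$\E(W_s-w)^{2k}\le C(\E Q_s^k+\Delta^{2k-2}\E Q_s)$. As $\E Q_s\le wm$, this completes the induction.
\end{proof}

\subsection{Genealogies and the Brownian CPP}

For $x,y\in\xi^o_t$, let $d(x,y)\le t$ be the time needed by their ancestral lineages to merge. Given $\sigma>0$, the \emph{rescaled family} is the measured ultrametric space
\[
\Fi_{t,\sigma}:=\big(\xi^o_t,\ d/t,\ \pi/\sigma\big).
\]
Compact metric spaces carrying a finite measure are given the Gromov--Hausdorff--Prokhorov (GHP) topology \cite{ADH13}. We call one such space an \emph{$\eps$-image} of another if it is its image, measure included, under a surjection that changes distances by at most $\eps$. Their GHP distance is then $O(\eps)$.

Take a Poisson point process on $(0,\infty)^2$ with intensity $dx\otimes h^{-2}dh$, and let $\ell$ be the position of the first atom of height $h>1$. Define the distance between two points of $[0,\ell)$ as the height of the highest atom between them. After completion, and with Lebesgue measure, this is a compact measured ultrametric space \cite{LUB17}. It is the \emph{killed Brownian CPP}, denoted by $\Ci$. Its mass $\ell$ is a standard exponential variable. (Masses are twice as large here as in \cite{LS16}.)

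We will recognize $\Ci$ through its discretizations. For an integer $L\ge2$, let $\mathcal T_L$ be the following marked plane tree with generations $0,\dots,L-1$. The vertices have i.i.d.\ exponential marks of mean $1/L$, and a vertex with mark $v$ has a Poisson number of children with mean $Lv$. When the last generation is not empty, we make it into a measured space $\mathcal S(\mathcal T_L)$. The masses are the marks, and two vertices whose most recent common ancestor is $H$ generations back are at distance $H/L$.

\begin{lemma}\label{lem:skel}
The last generation of $\mathcal T_L$ is not empty with probability $1/L$. Conditional on this event, $\mathcal S(\mathcal T_L)$ has the law of a $(1/L)$-image of $\Ci$.
\end{lemma}

\begin{proof}
The unmarked tree is a Galton--Watson tree with offspring law $(2^{-k-1})_{k\ge0}$, and it is independent of the marks of the last generation. Its contour is a simple random walk reflected at $L-1$ and stopped at $-1$. By the gambler's ruin formula, level $L-1$ is reached with probability $1/L$, and the values of $H$ for consecutive vertices of that level form an i.i.d.\ sequence with $\P(H>k)=1/(k+1)$, stopped at the first value $H\ge L$.

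In the CPP, the atoms higher than $1/L$ cut the line into i.i.d.\ exponential intervals of mean $1/L$. Their heights are i.i.d., independent of these intervals, and $H=\lceil Lh\rceil-1$ has the law above. Moreover $h>1$ exactly when $H\ge L$. It remains to collapse each interval to a point.
\end{proof}

\section{The Density of Ancestors on an Arbitrary Network}\label{sec:upper}

Moments do not detect families that survive while staying very small. The next bound will rule them out. Bounds of this order are known on $\Z^d$ \cite{BG80} and on transitive graphs \cite{HLYZ22}. We need one that holds site by site on every network.

\begin{proposition}\label{prop:upper}
For every $t>0$ there is a probability measure $\kappa_t$ on $[0,t]$ such that, on every network and for every site $o$,
\[
\rho_t(o)\le\frac{40}{t}\int P_rg_t(o)\,\kappa_t(dr).
\]
\end{proposition}

\begin{proof}
We show that for all $t,s>0$,
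\begin{equation}\label{eq:rec}
\rho_{t+s}\le\frac34P_s\rho_t+\frac1{2s}\cdot\frac1s\int_0^sP_rg_s\,dr .
\end{equation}
The proposition follows by applying \eqref{eq:rec} between the successive times $(4/5)^kt$, $k\ge0$, because $\rho\le1$, $g_s$ increases with $s$, and $\frac52\sum_{k\ge0}(\frac34\cdot\frac54)^k=40$.

Start coalescing walks from a set $S\subseteq V$. Let $h_r(z)$ be the probability that $z$ is occupied at time $r$, and put $\bar h_r(z):=\sum_{x\in S}p_r(x,z)\le\Delta$. Let $N$ be the number of $x\in S$ whose walk is at $o$ at time $s$, and set
\[
b:=\bar h_s(o)-h_s(o)=\E(N-1)_+ .
\]
Since $N\le2(N-1)$ when $N\ge2$,
\begin{equation}\label{eq:N}
\bar h_s(o)=\E N\le\P(N=1)+2b .
\end{equation}

Fix $x\in S$. Let $X$ be a walk from $x$, and let $(Y^y)_{y\in S}$ be walks from the points $y$, all independent. Enumerate $S\setminus\{x\}$ and declare $Y^y$, $y\ne x$, \emph{dead} from the time it meets a living walk of smaller index. Dead walks keep moving. The living walks form a coalescing system started from $S\setminus\{x\}$. Hence $\P(N=1)$ is the sum over $x$ of the probability that $X_s=o$ and that $X$ meets no living walk by time $s$.

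We weight collisions as in the theory of Martin capacity \cite{BPP95}:
\[
I_y:=\frac1s\int_0^s\frac{\one\{Y^y_r=X_r\}}{\bar h_r(X_r)}\,dr,\qquad I:=\sum_{y\in S\setminus\{x\}}I_y .
\]
Let $I^\dagger$ be the part of $I$ that comes from walks dead at the time of the collision. If $X$ meets no living walk, then $I=I^\dagger$. As $1\le(1-I)^2+2I$, we get
\begin{equation}\label{eq:alone}
\P(N=1)\le\sum_{x\in S}\E\big[(1-I)^2+2I^\dagger;\ X_s=o\big].
\end{equation}

Removing $x$ from $S$ lowers $h_r(z)$ by at most $p_r(x,z)$. So the mean number of dead walks at $z$ at time $r$ is at most $\bar h_r(z)-h_r(z)$. These walks are independent of $X$, and $h_s(o)\le\sum_zh_r(z)p_{s-r}(z,o)$. Therefore
\[
\sum_{x\in S}\E[I^\dagger;X_s=o]\le\frac1s\int_0^s\sum_z\big(\bar h_r(z)-h_r(z)\big)p_{s-r}(z,o)\,dr\le b .
\]

Given $X$, the variables $(I_y)_{y\in S}$ are independent and their means add up to $1$. Thus
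\begin{align*}
\E[(1-I)^2\mid X]&=\E[I_x\mid X]^2+\sum_{y\ne x}\Var(I_y\mid X)\\
&\le\sum_{y\in S}\E[I_y^2\mid X]=\frac2{s^2}\iint_{0<r<r'<s}\frac{p_{r'-r}(X_r,X_{r'})}{\bar h_{r'}(X_{r'})}\,dr\,dr' .
\end{align*}
Take the expectation on $\{X_s=o\}$ and sum over $x$. The integrand becomes
\[
\sum_{z,z'}\frac{\bar h_r(z)\,p_{r'-r}(z,z')^2}{\bar h_{r'}(z')}\,p_{s-r'}(z',o)\le\sum_{z'}\Big(\sup_zp_{r'-r}(z,z')\Big)p_{s-r'}(z',o),
\]
because $\sum_z\bar h_r(z)p_{r'-r}(z,z')=\bar h_{r'}(z')$. By reversibility, the double integral of the right-hand side is at most $\pi(o)\int_0^sP_rg_s(o)\,dr$.

With \eqref{eq:N} and \eqref{eq:alone}, this gives $\bar h_s(o)\le4b+2\pi(o)s^{-2}\int_0^sP_rg_s(o)\,dr$, that is,
\[
h_s(o)\le\frac34\bar h_s(o)+\frac{\pi(o)}{2s^2}\int_0^sP_rg_s(o)\,dr .
\]
Now take for $S$ the set occupied at time $t$ by coalescing walks started from every site. Then $h_s(o)$ and $\bar h_s(o)$ have means $\pi(o)\rho_{t+s}(o)$ and $\pi(o)P_s\rho_t(o)$, which proves \eqref{eq:rec}.
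\end{proof}

\section{Linear Variance and the Killed Brownian CPP}\label{sec:core}

We now let the network and its root $o$ be random. Expectation over the rooted network is written $\bE$, while $\P$ and $\E$ refer to the population on a given network. The rooted network is \emph{stationary} if $\bE P_sf(o)=\bE f(o)$ for all $s$ and all measurable functions $f\ge0$ of its isomorphism class. Transitive networks are stationary, and so is any finite network whose root is drawn proportionally to $\pi$.

Consider a sequence of stationary rooted networks, with deterministic times $t=t_n>0$ and scales $\sigma=\sigma_n\to\infty$. The index $n$ is omitted, and limits are taken as $n\to\infty$.

\begin{theorem}\label{thm:core}
Assume that there is a constant $C_0$ such that for every $r\in(0,1]$:
\begin{enumerate}
\item[\rm(A1)] $\bE|\gamma_{rt}(o)/\sigma-2r|\to0$;
\item[\rm(A2)] for $n$ large enough, $\sup_x\gamma_{rt}(x)\le C_0r\sigma$ almost surely;
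\item[\rm(A3)] the variables $\sigma g_t(o)/t$ are uniformly integrable.
\end{enumerate}
Then $\bE|\sigma\rho_{rt}(o)-1/r|\to0$ for every $r\in(0,1]$. Moreover, for every bounded GHP-continuous function $F$,
\begin{equation}\label{eq:cpp}
\E\big[F(\Fi_{t,\sigma})\mid\xi^o_t\ne\emptyset\big]\longrightarrow\E F(\Ci)\quad\text{in probability.}
\end{equation}
\end{theorem}

Before proving the theorem, we record what it says about conditioned samples.

\begin{corollary}\label{cor:sample}
Under the same assumptions, for every integer $k\ge1$,
\[
\frac{\bE\big[\pi(o)^{-1}\E[(W^o_t)^kF(\Fi_{t,\sigma})]\big]}{\bE\big[\pi(o)^{-1}\E[(W^o_t)^k]\big]}\longrightarrow\frac{\E[\ell^kF(\Ci)]}{k!}.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:core}, $\sigma\pi(o)^{-1}\E[((W^o_t/\sigma)^k\wedge R)F(\Fi_{t,\sigma})]$ converges in $L^1$ to $\E[(\ell^k\wedge R)F(\Ci)]$. By Lemma~\ref{lem:mom} and (A2), removing the truncation at $R$ costs $O(1/R)$, uniformly in large $n$.
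\end{proof}

\begin{remark}
On a fixed finite network, draw $k$ individuals independently and proportionally to $\pi$, and condition them to have the same ancestor $t$ time units ago. This is the averaged conditioning of \cite{LS16}. The ratio in the corollary, with the root drawn proportionally to $\pi$, is exactly the mean of $F$ on the family of this ancestor. The limit is the CPP with heights restricted to $(0,1)$, stopped at an independent Gamma variable of shape $k+1$. By \cite[Lemma~5.3]{LS16}, the limiting tree of the sample is coded by $k-1$ i.i.d.\ uniform depths.
\end{remark}

\subsection{The Branching Approximation}

Let $u_r(\lambda):=\lambda/(1+r\lambda)$, the Laplace exponent of Feller's diffusion. We have
\[
u_r\circ u_{r'}=u_{r+r'},\qquad u_r(\lambda)=\int_0^\infty(1-e^{-\lambda y})\,r^{-2}e^{-y/r}\,dy .
\]
In what follows, $B_1,\dots,B_j$ are disjoint finite sets with union $B$, and $v_i:=\pi(B_i)/\sigma$, $v:=\pi(B)/\sigma$.

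\begin{lemma}\label{lem:step}
Let $\delta,\sigma>0$ and $K\ge1$ satisfy $\Delta+\sup_x\gamma_\delta(x)\le C_1\sigma/K$. Let $a_1,\dots,a_j\in[0,\Lambda]$ and $Y:=\sum_ia_iW^{B_i}_\delta/\sigma$. Then
\[
\E e^{-Y}-e^{-\sum_iu_{1/K}(a_i)v_i}=\frac{e^{-\E Y}}2\Big(\Var Y-\frac2K\sum_ia_i^2v_i\Big)+O\big(K^{-3/2}v(1+v)\big),
\]
where the implicit constant depends only on $j$, $\Lambda$ and $C_1$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:mom} with $k=1,2$ and the Cauchy--Schwarz inequality give
\[
\E|W^{B_i}_\delta/\sigma-v_i|^3\le CK^{-3/2}v(1+v)^{1/2}.
\]
Since $Y\ge0$, Taylor's formula shows that $\E e^{-Y}$ equals $e^{-\E Y}(1+\frac12\Var Y)$ up to the stated error. Next, $\E Y=\sum_ia_iv_i$ and $0\le u_{1/K}(a)=a-a^2/K+O(K^{-2})$. Hence the second term on the left equals $e^{-\E Y}(1+K^{-1}\sum_ia_i^2v_i)+O(K^{-2}v(1+v))$.
\end{proof}

For the rest of this section we assume (A1)--(A3). Given an integer $K\ge1$ and a multiple $r\le1$ of $1/K$, define
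\[
e_K(B):=\frac1{\sigma^2}\Big(\sum_{z\in B}\pi(z)\Big|\gamma_{t/K}(z)-\frac{2\sigma}K\Big|+D_{t/K}(B)\Big),\qquad
\Err_{K,r}(B):=\sum_{0\le k<rK}\E\,e_K(\xi^B_{kt/K}).
\]

\begin{proposition}\label{prop:branch}
Fix $K$. For $n$ large enough and all $\lambda_1,\dots,\lambda_j\in[0,\Lambda]$,
\begin{equation}\label{eq:laplace}
\Big|\E e^{-\sum_i\lambda_iW^{B_i}_{rt}/\sigma}-e^{-\sum_iu_r(\lambda_i)v_i}\Big|\le C\Big(\Err_{K,r}(B)+K^{-1/2}v(1+v)\Big),
\end{equation}
where $C$ depends only on $j$, $\Lambda$ and $C_0$. Moreover,
\begin{equation}\label{eq:small}
\sigma\,\bE\,\Err_{K,1}(\{o\})\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta=t/K$. For large $n$, Lemma~\ref{lem:step} applies with $C_1=C_0+1$. Expand $\Var Y$ over the sites of $B$. The covariances between distinct sites all have the same sign, so that
\[
\Big|\Var Y-\frac2K\sum_ia_i^2v_i\Big|\le\Lambda^2e_K(B).
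\]
Put $f_k:=\E\exp(-\sum_iu_{r-k/K}(\lambda_i)W^{B_i}_{k\delta}/\sigma)$. To bound $f_{k+1}-f_k$, condition on the past at time $k\delta$ and apply the lemma to the sets $\xi^{B_i}_{k\delta}$, with $a_i=u_{r-(k+1)/K}(\lambda_i)\le\Lambda$. The variable $W^B_{k\delta}/\sigma$ has mean $v$ and second moment at most $v^2+C_0v$. Summing over $k<rK$ gives \eqref{eq:laplace}.

By \eqref{eq:first}, \eqref{eq:key} and stationarity,
\[
\sigma\,\bE\frac{\Err_{K,1}(\{o\})}{\pi(o)}=K\,\bE\Big|\frac{\gamma_\delta(o)}\sigma-\frac2K\Big|+\frac{K\bE\gamma_\delta(o)-\bE\gamma_t(o)}\sigma .
\]
Both terms tend to $0$ by (A1), and $\pi(o)\le\Delta$.
\end{proof}

\subsection{The Survival Probability}

Let $\mu_r(dy):=\sigma\pi(o)^{-1}\,y\,\P(W^o_{rt}/\sigma\in dy)$ be the size-biased law of the rescaled mass. As in \cite{BG80,CP04}, its limit and a crude upper bound together give the sharp survival probability.

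\begin{proposition}\label{prop:surv}
For rational $r\in(0,1]$, the measure $\mu_r$ converges weakly, in probability, to $r^{-2}ye^{-y/r}dy$. For all $r\in(0,1]$, $\bE|\sigma\rho_{rt}(o)-1/r|\to0$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:laplace} to $B=\{o\}$ and divide by $v=\pi(o)/\sigma$. Let $n\to\infty$, using \eqref{eq:small}, and then $K\to\infty$. This gives
\[
\int_0^\lambda\Big(\int e^{-ay}\mu_r(dy)\Big)da=\frac\sigma{\pi(o)}\E\big[1-e^{-\lambda W^o_{rt}/\sigma}\big]\longrightarrow u_r(\lambda)\quad\text{in }L^1 .
\]
The Laplace transform of $\mu_r$ is monotone, so it converges to $u_r'(\lambda)=(1+r\lambda)^{-2}$. This is the first assertion.

For the second, we may take $r$ rational by monotonicity. Since $\sigma\rho_{rt}(o)=\int y^{-1}\mu_r(dy)$, the first assertion gives $(1/r-\sigma\rho_{rt}(o))_+\to0$ in probability. It remains to prove that $\limsup\bE\,\sigma\rho_{rt}(o)\le1/r$.

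Take a rational $r'\in(0,r)$ and put $f:=\sigma\rho_{(r-r')t}$. By Proposition~\ref{prop:upper}, (A3), Jensen's inequality and stationarity, the variables $f(o)$ are uniformly integrable. Given $\xi^o_{r't}$, the probability of survival until time $rt$ is at most $\sum_{z\in\xi^o_{r't}}\pi(z)f(z)/\sigma$. We use this bound on $\{W^o_{r't}\le\eps\sigma\}$, with $f\le R+(f-R)_+$ and \eqref{eq:first}:
\[
\bE\,\sigma\rho_{rt}(o)\le\bE\int_{y>\eps}\frac{\mu_{r'}(dy)}y+R\,\bE\mu_{r'}([0,\eps])+\bE(f(o)-R)_+ .
\]
The first term has a limit at most $1/r'$. Let $n\to\infty$, $\eps\to0$, $R\to\infty$ and $r'\uparrow r$, in this order.
\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}

Only \eqref{eq:cpp} is left. Put all the networks on one probability space. Every subsequence has a further subsequence along which countably many given convergences in probability hold almost surely. By Propositions~\ref{prop:branch} and~\ref{prop:surv} and stationarity, we may therefore assume that the networks are deterministic, that the measures $\mu_r$ converge for rational $r$, and that
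\begin{equation}\label{eq:det}
\sigma\,\Err_{K,1}(\{o\})\to0,\qquad P_{kt/L}\big|\sigma\rho_{t/L}-L\big|(o)\to0
\end{equation}
for all integers $K,L\ge1$ and $0\le k<L$. Fix $L\ge2$ and let $\delta=t/L$.

\begin{lemma}\label{lem:poisson}
Let $B_1,\dots,B_j$ depend on $n$, with $j$ fixed and $v_i\to\bar v_i\in(0,\infty)$. Suppose that
\begin{equation}\label{eq:good}
\Err_{K,1/L}(B)\to0\ \text{ for every multiple $K$ of $L$},\qquad\sum_{z\in B}\pi(z)\big|\rho_\delta(z)-L/\sigma\big|\to0 .
\end{equation}
Let $\Xi_i$ be the point measure of the nonzero values among $(W^z_\delta/\sigma)_{z\in B_i}$. Then $\Xi_1,\dots,\Xi_j$ converge jointly in law, as finite measures on $(0,\infty)$, to independent Poisson measures with intensities $\bar v_iL^2e^{-Ly}dy$.
\end{lemma}

\begin{proof}
Fix an integer $M$ and $\eps>0$. As $\pi\le\Delta=o(\sigma)$, we can cut each $B_i$ into $M$ parts of mass $(\bar v_i/M+o(1))\sigma$. Apply \eqref{eq:laplace} to these $jM$ parts, and let $n\to\infty$ and then $K\to\infty$. The rescaled masses of their descendants at time $\delta$ converge jointly to independent variables. For a part of $B_i$, the limit is the sum of the atoms of a Poisson measure with intensity $(\bar v_i/M)L^2e^{-Ly}dy$.

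Let $N$ be the number of sites of $B$ that have descendants at time $\delta$. Let $N'\le N$ be the number of parts whose descendants have mass larger than $\eps\sigma$. By \eqref{eq:good}, $\E N\to L\sum_i\bar v_i$. Therefore
\[
\limsup\P(N\ne N')\le\sum_i\Big(L\bar v_i-M\big(1-\exp(-L\bar v_ie^{-L\eps}/M)\big)\Big)=O(M^{-1}+\eps).
\]
When $N=N'$, the atoms of $\Xi_i$ are exactly those of the $M$ rescaled masses attached to $B_i$ that exceed $\eps$. These converge in law to their analogues for the limiting variables. The latter coincide with the atoms of the announced Poisson measures outside an event of probability $O(M^{-1}+\eps)$. Let $M\to\infty$ and $\eps\to0$.
\end{proof}

We now attach to the family a marked tree $T$ with generations $0,\dots,L-1$. Generation $k$ consists of the individuals of $\xi^o_{k\delta}$ that have descendants at time $(k+1)\delta$. The mark of such an individual is the mass of these descendants divided by $\sigma$, and its parent is its ancestor at time $(k-1)\delta$. Siblings are ordered uniformly at random.

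Condition on $\{\xi^o_\delta\ne\emptyset\}$, an event whose probability is of order $1/\sigma$ by \eqref{eq:det}. We claim that $T$ converges in law to $\mathcal T_L$. The mark of the root has law $y^{-1}\mu_{1/L}(dy)/(\sigma\rho_\delta(o))$, which converges to $Le^{-Ly}dy$. Assume the claim for generations $0,\dots,k-1$, where $1\le k\le L-1$. The vertices of generation $k-1$ partition $B=\xi^o_{k\delta}$ into sets $B_i$ whose rescaled masses are their marks. By the Markov property and \eqref{eq:first}, the two quantities in \eqref{eq:good} have unconditional means at most
\[
\Err_{K,1}(\{o\})\qquad\text{and}\qquad\frac{\pi(o)}\sigma P_{k\delta}|\sigma\rho_\delta-L|(o).
\]
Both are $o(1/\sigma)$, so \eqref{eq:good} holds in conditional probability. By Skorokhod's representation theorem and the Markov property at time $k\delta$, Lemma~\ref{lem:poisson} extends the convergence to generation $k$. This proves the claim.

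The family survives until time $t$ exactly when the last generation of $T$ is not empty. On this event, mapping each individual to its ancestor at time $t-\delta$ shows that $\mathcal S(T)$ is a $(1/L)$-image of $\Fi_{t,\sigma}$. By the claim and Lemma~\ref{lem:skel}, conditional on survival, $\mathcal S(T)$ converges in law to a $(1/L)$-image of $\Ci$. Letting $L\to\infty$ gives \eqref{eq:cpp}.\qed

\section{Genealogies in Two Classes of Structured Populations}

\subsection{Homogeneous Populations}\label{sec:hom}

A network is \emph{transitive} if $\pi\equiv1$ and the permutations of $V$ that preserve $c$ act transitively. Here we take $\Delta=1$. The functions $\rho_s,\gamma_s,g_s$ are constant on $V$, and we write them $\rho(s),\gamma(s),g(s)$. Let $p(s):=p_s(o,o)$. By the Cauchy--Schwarz inequality $\sup_yp_s(o,y)=p(s)$, so
\[
g(t)=\int_0^tp(s)\,ds .
\]

\begin{theorem}\label{thm:hom}
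Consider any sequence of transitive networks and any times $t=t_n>0$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $t\,p(t)/g(t)\to0$.
\item[\rm(b)] $\rho(rt)/\rho(t)\to1/r$ for every $r\in(0,1]$.
\item[\rm(c)] For some $\sigma=\sigma_n>0$, the law of $\Fi_{t,\sigma}$ given $\xi^o_t\ne\emptyset$ converges to the law of $\Ci$.
\end{enumerate}
When they hold, $\rho(t)\sim g(t)/t$, and {\rm(c)} and Corollary~\ref{cor:sample} hold with $\sigma=t/g(t)$.
\end{theorem}

The proof starts with two lemmas on the second moment $m(s):=\E(W^o_s)^2=1+\gamma(s)$. The first shows that $m$ is a renewal function.

\begin{lemma}\label{lem:renewal}
For all $s,a>0$,
\begin{equation}\label{eq:renewal}
\int_0^sp(2r)\,m(s-r)\,dr=s,
\end{equation}
and
\begin{equation}\label{eq:bounds}
\frac{2s}{g(2s)}\le m(s)\le\frac{2(s+a)}{g(2a)},\qquad\frac{g(s)}{3s}\le\frac1{m(s)}\le\rho(s)\le\frac{40\,g(s)}s .
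\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be the meeting time of independent walks $X,Y$ started from $x,y$. By transitivity, the measure $\nu(dr):=\sum_{x,y}\P_{x,y}(\tau\in dr,X_\tau=z)$ on $[0,\infty)$ does not depend on $z$. We decompose at time $\tau$ the event that both walks are at $o$ at time $s$, first for coalescing walks and then for independent ones:
\[
m(s)=\int_{[0,s]}\nu(dr)\sum_zp_{s-r}(z,o)=\nu([0,s]),\qquad
1=\sum_{x,y}p_s(x,o)p_s(y,o)=\int_{[0,s]}\nu(dr)\,p(2(s-r)).
\]
Integrating the second identity in $s$ gives \eqref{eq:renewal}. As $m$ is nondecreasing, \eqref{eq:renewal} at times $s$ and $s+a$ gives the bounds on $m$. The choice $a=s/2$ gives $m(s)\le3s/g(s)$. The bounds on $\rho$ are the Cauchy--Schwarz inequality and Proposition~\ref{prop:upper}.
\end{proof}

\begin{lemma}\label{lem:linear}
If {\rm(a)} holds, then $\sigma:=t/g(t)\to\infty$ and $m(rt)/\sigma\to2r$ for every $r>0$. Conversely, {\rm(a)} holds as soon as there is a sequence $\sigma$ such that
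\begin{equation}\label{eq:linear}
m(rt)/\sigma\to2r\quad\text{for every }r\in(0,1/2].
\end{equation}
\end{lemma}

\begin{proof}
Assume (a). By the spectral theorem, $p$ is nonincreasing and log-convex. Given $r\in(0,1)$, choose $\beta\in(0,1)$ with $r=\beta r/2+1-\beta$. As $(rt/2)\,p(rt/2)\le g(t)$,
\[
\frac{t\,p(rt)}{g(t)}\le\Big(\frac2r\Big)^{\beta}\Big(\frac{t\,p(t)}{g(t)}\Big)^{1-\beta}\longrightarrow0 .
\]
Hence $g(rt)\sim g(t)$ for every $r>0$. Since $g(rt)\le rt$, we get $\sigma\to\infty$. The limit of $m(rt)/\sigma$ follows from \eqref{eq:bounds} with $a=\eps t$, letting $\eps\to0$.

Now assume \eqref{eq:linear}. By monotonicity the convergence is uniform on $[0,1/2]$. We have $\sigma\sim m(t/2)$, and $t/g(t)\le m(t/2)\le2t/g(t)$ by \eqref{eq:bounds}. So the measures $\sigma p(2at)\,da$ on $[0,1/2]$ have bounded mass, and \eqref{eq:renewal} gives
\[
f(r):=\sigma\int_0^r(r-a)\,p(2at)\,da\longrightarrow\frac r2,\qquad 0\le r\le\tfrac12 .
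\]
The second difference $f(\frac12)-2f(\frac38)+f(\frac14)$ therefore tends to $0$. It is at least $\sigma p(t)/64$, because $f''\ge\sigma p(t)$ on $[0,1/2]$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
\emph{{\rm(a)} implies the other statements.} With $\sigma=t/g(t)$, Lemma~\ref{lem:linear} gives (A1) and (A2), and (A3) is trivial. Theorem~\ref{thm:core} applies.

\smallskip
\emph{{\rm(c)} implies {\rm(a)}.} Condition on survival. By \eqref{eq:bounds} and Lemma~\ref{lem:mom}, the variable $W^o_t/m(t)$ has mean at least $1/120$ and a bounded fourth moment. The Paley--Zygmund inequality and the tightness of $W^o_t/\sigma$ then force $m(t)=O(\sigma)$. Thus $(W^o_t/\sigma)^2$ is uniformly integrable.

By the Markov property at time $(1-r)t$, the unconditional mean number of ordered pairs in $\xi^o_t$ with $d(x,y)\le rt$ is $m(rt)$. The space $\Ci$ has on average $1/r$ balls of radius $r$, with independent exponential masses of mean $r$, and almost surely no pair at distance exactly $r$. Hence $m(rt)/(\rho(t)\sigma^2)\to2r$. This is \eqref{eq:linear} for the sequence $\rho(t)\sigma^2$.

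\smallskip
\emph{{\rm(b)} implies {\rm(a)}.} We first find a shorter time scale on which (a) holds. Let $s_j=2^{-j}t$. Choose integers $J\to\infty$ so slowly that $s_j\rho(s_j)\sim t\rho(t)$ uniformly in $j\le2J$. By \eqref{eq:bounds}, $g(s_j)\ge g(t)/200$ for these $j$ and large $n$. Also $\sum_{j\ge0}s_jp(s_j)\le2g(t)$, since $p$ is nonincreasing. So there is $j\in(J,2J]$ with $s_jp(s_j)/g(s_j)\le400/J$. Put
\[
K:=2^j\to\infty,\qquad\delta:=t/K,\qquad\sigma:=1/\rho(t).
\]
The first part of the proof, applied to the times $\delta$, gives $m(\delta)\sim\gamma(\delta)\sim2/\rho(\delta)\sim2\sigma/K\to\infty$.

Next we show that any appreciable competition would raise the survival probability. Let $Z_k:=W^o_{k\delta}/\sigma$ for $k\le K$. Then $\E Z_k=1/\sigma$, and $\E Z_k^2=O(1/\sigma)$ by \eqref{eq:key}. Fix $\lambda\ge1$ and let $a_k:=u_{1-(k+1)/K}(\lambda)$. We sum the expansions of Lemma~\ref{lem:step} for the single sets $\xi^o_{k\delta}$, as in the proof of Proposition~\ref{prop:branch}, but now keep the sign of $D_\delta$:
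\[
\sigma\,\E\big[1-e^{-\lambda Z_K}\big]=u_1(\lambda)+\frac1{2\sigma}\sum_{k<K}a_k^2\,\E\big[e^{-a_kZ_k}D_\delta(\xi^o_{k\delta})\big]+o(1).
\]
The left-hand side is at most $\sigma\rho(t)=1$, and $1/2\le a_k\le2$ for $k<K/2$. Since $u_1(\lambda)\to1$ as $\lambda\to\infty$, it follows that
\[
\sum_{k<K/2}\E\big[e^{-2Z_k}D_\delta(\xi^o_{k\delta})\big]=o(\sigma).
\]
We can remove the exponential factor. Indeed $D_\delta(\xi^o_{k\delta})\le\gamma(\delta)\sigma Z_k$, so the events $\{Z_k>R\}$ contribute $O(\sigma/R)$ to $\sum_{k<K/2}\E D_\delta(\xi^o_{k\delta})$. This sum is therefore $o(\sigma)$. By \eqref{eq:key}, $\gamma(k\delta)=k\gamma(\delta)-o(\sigma)$ uniformly in $k\le K/2$, which gives \eqref{eq:linear}.
\end{proof}

\begin{corollary}\label{cor:graphs}
Consider the voter model on an infinite, connected, locally finite, vertex-transitive graph, each individual being replaced at rate $1$ from a uniform neighbour. If the volume growth is not linear, then as $t\to\infty$,
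\[
\rho(t)\sim\frac1t\int_0^tp(s)\,ds,
\]
and $\Fi_{t,t/g(t)}$ conditioned on survival converges in law to $\Ci$. If the growth is linear, then {\rm(b)} and {\rm(c)} fail along every sequence $t_n\to\infty$.
\end{corollary}

\begin{proof}
On such a graph, either the growth is linear and $p(s)\asymp s^{-1/2}$, or the growth is at least quadratic and $p(s)=O(1/s)$ \cite[Sections~5 and~14]{W00}. In the first case (a) fails. In the second, (a) is clear if $g(\infty)=\infty$. If $g(\infty)<\infty$, then $tp(t)\to0$ because $p$ is monotone and integrable.
\end{proof}

\begin{remark}
On $\Z^2$ the formula gives $\rho(t)\sim(\log t)/(\pi t)$, as in \cite{BG80}. The criterion is just as easy to use on finite graphs. On the torus $(\Z/N\Z)^2$ with $N\to\infty$, we have $p(s)\asymp(1+s)^{-1}+N^{-2}$, so the CPP appears exactly when $1\ll t\ll N^2\log N$.
\end{remark}

\subsection{Random Habitats}\label{sec:rand}

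We turn to connected graphs with degrees between $1$ and $\Delta$, and take $c(x,y)=\one\{x\sim y\}$. We allow either $\pi=\deg$ (the classical voter model) or $\pi\equiv1$ (unit rate on each directed edge).

A random rooted graph, with expectation $\bE^0$, is \emph{unimodular} if it satisfies the mass transport principle $\bE^0\sum_xf(o,x)=\bE^0\sum_xf(x,o)$ for all measurable functions $f\ge0$ of the isomorphism class of the doubly rooted graph \cite{AL07}. A finite graph with a uniform root is an example. The graph is \emph{ergodic} if the events that do not depend on the root are trivial. Mass transport was applied to voter families in \cite{FHJ18,HLYZ22}. We write $\tau_{x,y}$ for the meeting time of independent walks from $x$ and $y$.

\begin{theorem}\label{thm:rand}
Let $(G_n,o)$ be unimodular random graphs converging locally in law to an ergodic unimodular graph $(G_\infty,o)$; the sequence may be constant. Let $t=t_n\to\infty$, and assume that
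\begin{equation}\label{eq:trans}
\lim_{L\to\infty}\limsup_{n\to\infty}\ \bE^0_n\int_L^{t}\sup_yp_s(o,y)\,ds=0 .
\end{equation}
Then the constant
\[
\alpha:=\frac{\bE^0_\infty\big[\pi(o)\sum_{y\sim o}\P(\tau_{o,y}=\infty)\big]}{\bE^0_\infty\pi(o)}
\]
is positive, $\bE_n^0\,|t\,\P(\xi^o_t\ne\emptyset)-\pi(o)/\alpha|\to0$, and \eqref{eq:cpp} holds with $\sigma=\alpha t$.
\end{theorem}

\begin{proof}
For $n\le\infty$, let $\bE_n$ be $\bE^0_n$ biased by $\pi(o)$. By mass transport and reversibility, this law is stationary. Its density lies between $1/\Delta$ and $\Delta$, so it suffices to check (A1)--(A3) under $\bE_n$. For fixed $s$, the quantities $\gamma_s(o)$, $\sum_zp_s(o,z)^2$ and $\sum_{y\sim o}\P(\tau_{o,y}>s)$ are bounded and continuous in the local topology, because degrees and rates are bounded.

\smallskip
\emph{Positivity of $\alpha$.} By \eqref{eq:trans} and local convergence, $\bE_\infty\int_0^\infty\sum_zp_s(o,z)^2ds<\infty$. So on $G_\infty$, two independent walks from $o$ spend a finite time together. Suppose that $\alpha=0$. By mass transport, walks from any two neighbours then meet almost surely. The two walks from $o$ would thus meet again after each separation. Each meeting lasts an exponential time of rate at most $2\Delta$, so their total time together would be infinite, a contradiction.

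\smallskip
\emph{Conditions {\rm(A2)} and {\rm(A3)}.} The predictable quadratic variation of $W^o$ grows at rate
\begin{equation}\label{eq:qv}
\sum_{x\in\xi^o_s}\sum_{y\sim x}(\pi(x)+\pi(y))\one\{y\notin\xi^o_s\}\le2\Delta^2W^o_s .
\end{equation}
Hence $\gamma_s\le2\Delta^2s$ at every site, which gives (A2). Condition (A3) follows from \eqref{eq:trans} and the bound $g_t(o)\le L+\int_L^t\sup_yp_s(o,y)\,ds$.

\smallskip
\emph{The mean of $\gamma$.} Take expectations in \eqref{eq:qv}. By mass transport from $o$ to $x$, and then across the edge $\{x,y\}$,
\[
\bE_n\gamma_s(o)=2\int_0^s\alpha_n(r)\,dr,\qquad\alpha_n(r):=\bE_n\sum_{y\sim o}\P(\tau_{o,y}>r).
\]
The function $\alpha_n$ is nonincreasing. We have $\alpha_n(L)\to\alpha_\infty(L)$ for fixed $L$, and $\alpha_\infty(L)\downarrow\alpha$. Two walks that meet stay together for one time unit with probability at least $e^{-2\Delta}$, so
\[
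\P(L<\tau_{o,y}\le t)\le e^{2\Delta}\int_L^{t+1}\sup_zp_s(o,z)\,ds .
\]
As $\sup_zp_s(o,z)/\pi(z)$ is nonincreasing in $s$, the integral over $[t,t+1]$ is at most $\Delta$ times the integral over $[t-1,t]$. By \eqref{eq:trans}, $\lim_L\limsup_n(\alpha_n(L)-\alpha_n(t))=0$. Therefore
\begin{equation}\label{eq:mean}
\bE_n\gamma_{rt}(o)/(rt)\longrightarrow2\alpha\qquad\text{for every }r\in(0,1].
\end{equation}

\smallskip
\emph{Condition {\rm(A1)}.} By \eqref{eq:key} and the monotonicity of $\gamma$ in time,
\begin{equation}\label{eq:subadd}
\gamma_s(o)\le\sum_{0\le k<\lceil s/L\rceil}P_{kL}\gamma_L(o)\qquad\text{for all }s,L>0 .
\end{equation}
On $G_\infty$, a square-integrable function of the rooted graph that is fixed by $P_L$ does not depend on the root, and so is constant. By the mean ergodic theorem, the right-hand side of \eqref{eq:subadd}, divided by $s$, converges in $L^1$ to $\bE_\infty\gamma_L(o)/L$ as $s\to\infty$. This constant tends to $2\alpha$ as $L\to\infty$. Hence
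\[
\bE_\infty(\gamma_s(o)/s-2\alpha)_+\longrightarrow0\qquad\text{as }s\to\infty .
\]
On $G_n$, inequality \eqref{eq:subadd}, Jensen's inequality, stationarity and local convergence give
\[
\limsup_n\bE_n\Big(\frac{\gamma_{rt}(o)}{rt}-2\alpha\Big)_+\le\bE_\infty\Big(\frac{\gamma_L(o)}L-2\alpha\Big)_+
\]
for every $L$. The left-hand side is thus $0$. Together with \eqref{eq:mean}, this proves (A1).
\end{proof}

\begin{corollary}\label{cor:perc}
Consider the classical voter model on the infinite cluster of supercritical bond percolation on $\Z^d$, $d\ge3$, conditioned to contain the origin. There is a constant $\alpha>0$ such that, as $t\to\infty$,
\[
t\,\P(\xi^0_t\ne\emptyset)\longrightarrow\deg(0)/\alpha
\]
in $L^1$ of the environment. The law of $\Fi_{t,\alpha t}$ given survival converges, in probability over the environment, to the law of $\Ci$.
\end{corollary}

\begin{proof}
The rooted cluster is unimodular and ergodic \cite{AL07}. By \cite[Theorem~1]{B04}, there is a random variable $S$ with a stretched exponential tail such that $p_s(0,y)\le Cs^{-d/2}$ whenever $s\ge S\vee|y|_1$. For $|y|_1>s$, the Carne--Varopoulos bound gives $p_s(0,y)\le Ce^{-cs}$. Hence $\int_0^\infty\sup_yp_s(0,y)\,ds$ has a finite mean, and \eqref{eq:trans} holds for the constant sequence.
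\end{proof}

\begin{remark}
On expanders of bounded degree, $p_s(x,y)\le C(|V|^{-1}+e^{-cs})$. Theorem~\ref{thm:rand} therefore covers every such sequence with an ergodic local limit, for all times $1\ll t\ll|V|$.
\end{remark}

\end{document}
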